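\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Pirr}{P_{\mathrm{irr}}}
\newcommand{\Preg}{P_{\mathrm{reg}}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hxi}{\widehat{\xi}}

\begin{document}

\title[The unramified irregular Deligne-Simpson problem]
{The unramified irregular Deligne-Simpson problem from star-shaped quivers}
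\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a punctured Riemann sphere carries an irreducible algebraic connection with prescribed unramified formal types. The number of poles, their orders and the conjugacy classes of formal monodromy are arbitrary. The answer is a condition on the roots of a quiver. When only one pole is irregular, it proves a conjecture of Boalch. The Stokes data form the open subset of a star-shaped multiplicative quiver variety on which certain matrices of arrows are invertible. We show that this subset is non-empty by computing an Euler class on a punctual Quot scheme.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the existence of irreducible linear differential equations on the Riemann sphere with prescribed behaviour at their singular points. We begin with the regular singular case, where the role of quivers is well understood. The question is then whether there are matrices in given conjugacy classes whose product is the identity and which have no common invariant subspace. This is the Deligne-Simpson problem \cite{Si,Ko}. Crawley-Boevey solved its additive analogue using the root system of a star-shaped quiver \cite{CB2}, and he conjectured a similar answer to the original problem \cite{CB3}. Crawley-Boevey and Shaw introduced multiplicative preprojective algebras and proved that the conjectured condition is sufficient \cite{CBS}. Its necessity was established recently by Crawley-Boevey and Hubery \cite{CBH} and by Shu \cite{Sh}, and a further proof is due to Hennecart \cite{He}.

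At an irregular singular point one prescribes the formal type, that is, the exponential factors and the formal monodromy. For unramified formal types the additive problem, which concerns systems on the trivial bundle, has been solved. This was done by Boalch \cite{B1} and by Hiroe and Yamakawa \cite{HY1} for one irregular pole, and by Hiroe \cite{Hi1} in general. These results do not decide the problem for connections. A system with no invariant constant subspace can be reducible as a connection, and an irreducible connection need not come from a system with the expected residues. Boalch conjectured the answer for the connections attached to simply-laced supernova graphs, which have one irregular pole \cite{B3}. Rigid connections are covered by Arinkin's algorithm \cite{Ar}, and some ramified problems with two poles are solved in \cite{KLMNS,JY}. To our knowledge, Boalch's conjecture has remained open, as has the case of several irregular poles.

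\medskip

Our use of open subsets has a precedent in Fairon's study of spin Ruijsenaars-Schneider systems \cite{F}, which extends \cite{CF}. There, one restricts the multiplicative quiver variety of a cyclic quiver to the open subset where the arrows of the cycle are invertible. After fixing the gauge, this subset becomes a variety attached to the Jordan quiver, and results pass from one quiver to the other. Similar open subsets appear twice in this paper. On the multiplicative side, inverting certain matrices of arrows of a star-shaped quiver produces the Stokes data. The change of variables is an unfolding of the irregular poles into regular ones, of the kind used by Hiroe and Yamakawa to relate wild and tame character varieties birationally \cite{HY2}. We claim no novelty for it, but we need its exact image and its effect on subobjects. On the additive side, inverting matrices of arrows of Hiroe's quiver produces systems on the trivial bundle.

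The main difficulty is that the open subset of Stokes data could be empty, in particular for non-generic parameters. To exclude this, we allow one extra pole with integer exponents, and we construct a compact family of systems parametrised by a punctual Quot scheme. The monodromy around the extra pole is a section of a vector bundle on this family. The Euler class of the bundle is nonzero, so the extra pole is an apparent singularity for some member of the family.

Our main result is Theorem \ref{Thm:Main}. Arbitrary unramified formal data define a quiver $\Gamma$, a sublattice $L$ of its root lattice, a vector $\alpha\in L$ and a character $\beta\mapsto\xi^\beta$ of $L$. Set $\Delta(\beta)=2-(\beta,\beta)$. We prove that an irreducible connection exists if and only if $\alpha$ is a positive root, $\xi^\alpha=1$, and
\[
\Delta(\alpha)>\Delta(\beta_1)+\dots+\Delta(\beta_l)
\]
whenever $\alpha$ is a sum of $l\geq 2$ positive roots $\beta_k\in L$ with $\xi^{\beta_k}=1$. The necessity of this condition is deduced from the regular singular case \cite{CBH,Sh,He}. Our proof of its sufficiency does not use those papers. Ramified formal types are not treated.

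\medskip

Section \ref{S:prel} collects the results that we use on roots, quiver varieties and Stokes data. In Section \ref{S:roots}, we attach two quivers to the formal data and compare their roots, with the proofs given in Appendix \ref{A:roots}. Section \ref{S:add} constructs a connection, possibly reducible, from the additive quiver variety. Two calculations needed there are placed in Appendix \ref{A:conn}. In Section \ref{S:mult}, we identify the Stokes data inside a multiplicative quiver variety and solve the problem.

\subsection{Notations}
We work over $\CC$, linear maps are composed from right to left, and $\ee(\nu)=\exp(2\pi\sqrt{-1}\,\nu)$. The coordinate on $\PP^1$ is $\zeta$, and the local coordinate $z=z_p$ at a point $p$ is $\zeta-p$, or $1/\zeta$ if $p=\infty$. If $V=\bigoplus_iV_i$ is graded by an ordered set, then $V_{\leq i}$, $V_{>i}$, \dots\ are the partial sums, and $\delta(R)$ is the block diagonal part of $R\in\End V$.

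We say that $M\in\Gl(V)$ is \emph{of type} $(\xi_k,m_k)_{k=1}^l$ if there is a flag $V=F_0\supset\dots\supset F_l=0$ with $\dim F_{k-1}/F_k=m_k$ and $(M-\xi_k)F_{k-1}\subset F_k$. If $\prod_k(M-\xi_k)=0$, the \emph{multiplicities} of $M$ with respect to the list $(\xi_k)$ are the $m_k$ given by the flag $F_k=(M-\xi_1)\cdots(M-\xi_k)V$.

\section{Preliminaries}\label{S:prel}

\subsection{Root systems}
Let $Q$ be a quiver without loops, with vertex set $Q_0$ and arrows $a:t(a)\to h(a)$. The lattice $\Z^{Q_0}$ has the symmetric bilinear form with
\[
(\beta,\beta)=2\sum_{u\in Q_0}\beta_u^2-2\sum_a\beta_{t(a)}\beta_{h(a)}\,,
\]
and we put $\Delta(\beta)=2-(\beta,\beta)$. Roots are those of the associated Kac-Moody algebra. We need two results of Kac \cite{K1,K2}.
\begin{enumerate}
\item[(K1)] Every root is positive or negative. A real root $\beta$ is indivisible, has $(\beta,\beta)=2$, and its reflection $\gamma\mapsto\gamma-(\gamma,\beta)\beta$ permutes the roots. An imaginary root has $(\beta,\beta)\leq0$, and its nonzero rational multiples lying in $\Z^{Q_0}$ are roots.
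\item[(K2)] A general representation of $Q$ of a given dimension is a direct sum of indecomposables whose dimension vectors $\beta_1,\dots,\beta_l$ are positive roots with $(\beta_k,\beta_{k'})\geq0$ for $k\neq k'$.
\end{enumerate}
Given a set $R$ of positive roots, $\Sigma(R)$ denotes the set of $\alpha\in R$ such that $\Delta(\alpha)>\sum_k\Delta(\beta_k)$ for every decomposition $\alpha=\beta_1+\dots+\beta_l$ with $l\geq2$ and $\beta_k\in R$.

\subsection{Additive quiver varieties}
Let $y=(a,a^*)_a$ be a representation of the double of $Q$ of dimension $\alpha$, on spaces $V_u$. The group $G=\prod_u\Gl(V_u)$ acts with moment map
\[
\mu(y)_u=\sum_{h(a)=u}aa^*-\sum_{t(a)=u}a^*a\,.
\]
For $\lambda\in\CC^{Q_0}$, the points of $\mu^{-1}(\lambda)$ are modules over the deformed preprojective algebra $\Pi^\lambda$.

\begin{thm}[\cite{CB1}]\label{Thm:add}
Let $\alpha$ be a positive root. Assume that $\lambda\cdot\alpha=0$ and that $\lambda\cdot\beta\neq0$ for $0<\beta<\alpha$. Then $\mu^{-1}(\lambda)$ is non-empty and consists of simple modules. The moment map has constant rank along it, and it is a principal $G/\CC^\times$-bundle over a smooth affine variety of dimension $\Delta(\alpha)$.
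\end{thm}

\subsection{Multiplicative quiver varieties of star-shaped quivers}\label{ss:star}
Let $X$ be a finite ordered set. For $x\in X$, let $\mathcal C_x\subset\Gl_n(\CC)$ be a conjugacy class, and list the roots of its minimal polynomial as $\xi_{x,1},\dots,\xi_{x,l_x}$. The star-shaped quiver has a centre $0$ and, for each $x$, a leg $[x,l_x-1]\to\dots\to[x,1]\to[x,0]=0$. A vector $\beta$ in its lattice is the same as a family of integers $m_{x,k}$, $1\leq k\leq l_x$, whose sum over $k$ does not depend on $x$. The correspondence is $\beta_{[x,k]}=\sum_{k'>k}m_{x,k'}$. Put $\xi^\beta=\prod\xi_{x,k}^{m_{x,k}}$, and let $R$ be the set of positive roots with $\xi^\beta=1$. The multiplicities of the classes $\mathcal C_x$ define a vector $\alpha$.

Crawley-Boevey and Shaw attach to these lists a multiplicative preprojective algebra $\Lambda$. Its representation space $\Rep(\Lambda,\alpha)$ is an affine variety, whose quotient is the multiplicative quiver variety. It carries regular functions $M_x$ with values in $\Gl_n(\CC)$ such that
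\begin{equation}\label{Eq:tame}
\prod_{x\in X}M_x=1\,,\qquad\prod_k(M_x-\xi_{x,k})=0\,.
\end{equation}

\begin{thm}[{\cite[Section 8 and Theorem 1.11]{CBS}}]\label{Thm:CBS}
\leavevmode
\begin{enumerate}
\item Every solution of \eqref{Eq:tame} in which each $M_x$ is of type $(\xi_{x,k},m_{x,k}(\alpha))_k$ comes from a point of $\Rep(\Lambda,\alpha)$.
\item A simple module in $\Rep(\Lambda,\alpha)$ gives an irreducible solution with $M_x\in\mathcal C_x$.
\item If $\alpha\in\Sigma(R)$, the simple modules are dense in $\Rep(\Lambda,\alpha)$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{CBH,Sh,He}]\label{Thm:CBH}
If $\prod_xM_x=1$ has an irreducible solution with $M_x\in\mathcal C_x$, then $\alpha\in\Sigma(R)$.
\end{thm}

\subsection{Stokes data}\label{ss:Stokes}
Fix a finite set $P\subset\PP^1$ containing $\infty$. For each $p\in P$, fix a non-empty finite family of distinct polynomials $f_i\in z^{-1}\CC[z^{-1}]$, $i\in I_p$. We say that an algebraic connection on $\PP^1\setminus P$ \emph{has exponents} $(f_i)$ if, at each $p$, it is isomorphic over $\CC(\!(z)\!)$ to a direct sum
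\[
\bigoplus_{i\in I_p}\big(d-df_i-B_i(z)\,dz/z\big)\,,\qquad B_i\in\End(\CC^{d_i})[\![z]\!]\,.
\]
The monodromy $h_i\in\Gl_{d_i}(\CC)$ of the regular singular part $d-B_i\,dz/z$ is the \emph{formal monodromy}. It is defined up to conjugation.

For $i\neq j$ in $I_p$, let $r_{ij}\geq1$ be the order of the pole of $f_i-f_j$. Put $r_{ii}=0$ and $r_p=\max r_{ij}$. For $1\leq s\leq r_p$, the condition $r_{ij}<s$ is an equivalence relation on $I_p$, whose classes we call the \emph{clusters of level} $s$. Those of level $1$ are singletons.

Suppose that $I_p$ is totally ordered so that all clusters are intervals, and let $V=\bigoplus_{i\in I_p}V_i$ be a graded space. Let $U_s^+$ and $U_s^-$ be the groups of block upper and block lower unipotent matrices with respect to the clusters of level $s$. Thus $U_s^+$ preserves the spaces $V_{\leq i}$, the group $U_s^-$ preserves the spaces $V_{\geq i}$, and $U_1^\pm\supset U_2^\pm\supset\cdots$. A \emph{local Stokes datum} at $p$ consists of such a graded space, a graded automorphism $h=\bigoplus h_i$, and elements $u_s^\pm\in U_s^\pm$. Its monodromy is
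\[
\Phi_p=h\,u_1^+u_1^-\,u_2^+u_2^-\cdots u_{r_p}^+u_{r_p}^-\,.
\]
A \emph{Stokes representation} is a vector space with a local Stokes datum at each $p\in P$, such that $\prod_p\Phi_p=1$ for a fixed order on $P$. Morphisms are linear maps which respect all the gradings and intertwine all the $h$ and $u_s^\pm$.

\begin{prop}\label{Pr:RHB}
For suitable orders on the sets $I_p$, the category of connections with exponents $(f_i)$ is equivalent to the category of Stokes representations. Under this equivalence, $h_i$ is the formal monodromy.
\end{prop}
\begin{proof}
This is the irregular Riemann-Hilbert correspondence \cite{M}, in the form given in \cite{B2}, after reordering the Stokes factors. Let $N_\ell^\pm\subset U_\ell^\pm$ be the subgroup whose off-diagonal blocks are supported on the pairs with $r_{ij}=\ell$. The level decomposition \cite[Section 7]{B2} writes $\Phi_p$ as $h$ times a product, over $\ell=1,\dots,r_p$, of $\ell$ pairs of free factors in $N_\ell^+\times N_\ell^-$. For $\ell<\ell'$, the groups $N_\ell^\pm$ normalise both $N_{\ell'}^+$ and $N_{\ell'}^-$. So factors of different levels can be moved past each other, at the cost of conjugating the one of higher level. Collect the $s$-th pairs of all levels $\ell\geq s$, and use the unique factorisation $U_s^\pm=N_s^\pm\cdots N_{r_p}^\pm$. These operations are invertible and compatible with morphisms.
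\end{proof}

We fix such orders from now on.

\section{Root lattice structure}\label{S:roots}

Let $I=\bigsqcup_pI_p$. For each $i\in I$ fix an integer $d_i\geq1$ and a conjugacy class $\mathcal C_i\subset\Gl_{d_i}(\CC)$, with $\sum_{i\in I_p}d_i=n$ for all $p$. The \emph{irregular Deligne-Simpson problem} asks whether there is an irreducible connection with exponents $(f_i)$ and formal monodromies $h_i\in\mathcal C_i$.

List the roots of the minimal polynomial of $\mathcal C_i$ as $\xi_{i,1},\dots,\xi_{i,l_i}$. Let $L$ be the lattice of families of integers $\beta=(m_{i,k})$ such that
\[
\rk\beta:=\sum_{i\in I_p}\sum_km_{i,k}
\]
does not depend on $p$. We call the $m_{i,k}$ the multiplicities of $\beta$, and we put
\[
d_i(\beta)=\sum_km_{i,k}\,,\qquad\xi^\beta=\prod_{i,k}\xi_{i,k}^{m_{i,k}}\,.
\]
The multiplicities of the classes $\mathcal C_i$ define a vector $\alpha\in L$ of rank $n$.

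\medskip

The first quiver is that of \cite{Hi1}. Write $P\setminus\{\infty\}=\Pirr\sqcup\Preg$, where $p\in\Preg$ if $I_p$ has one element. The quiver $\Gamma$ has vertices $[i,k]$ for $i\in I$ and $0\leq k<l_i$, except that $[j,0]$ is omitted when $j\in I_p$ and $p\in\Preg$. We abbreviate $[i,0]$ to $i$. The arrows are as follows.
\begin{itemize}
\item There is an arrow $[i,k]\to[i,k-1]$ whenever both vertices exist.
\item There are $r_{ij}-1$ arrows $i\to j$ for $i<j$ in the same set $I_p$.
\item For each $i\in I_\infty$, there is an arrow $j\to i$ for every $j\in I_p$ with $p\in\Pirr$, and an arrow $[j,1]\to i$ for every $j\in I_p$ with $p\in\Preg$ and $l_j\geq2$.
\end{itemize}
Setting $\beta_{[i,k]}=\sum_{k'>k}m_{i,k'}$ identifies $L$ with the sublattice of $\Z^{\Gamma_0}$ defined by
\[
\sum_{j\in I_p}\beta_j=\sum_{i\in I_\infty}\beta_i\qquad\text{for all }p\in\Pirr\,.
\]
Let $R_\xi$ be the set of positive roots $\beta$ of $\Gamma$ which lie in $L$ and satisfy $\xi^\beta=1$.

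\medskip

The second quiver is star-shaped. For each $p$, each $1\leq s\leq r_p$ and each cluster $c\subset I_p$ of level $s$, choose $t_{s,c}\in\CC^\times$. We require that no non-trivial monomial in all these numbers lies in the group generated by the $\xi_{i,k}$. On a space graded by $I_p$, let $t_s$ act on $V_i$ by $t_{s,c}$ for $i\in c$. Put $t_0=(t_1\cdots t_{r_p})^{-1}$, and write $t_{0,i}$ for its value on $V_i$.

We apply \S\ref{ss:star} to the set $X=\{(p,s)\mid p\in P,\ 0\leq s\leq r_p\}$, ordered lexicographically, with the following \emph{unfolded classes}.
\begin{itemize}
\item At $(p,0)$, take the class of $ht_0$, where $h_i\in\mathcal C_i$. Its list is $(t_{0,i}\xi_{i,k})$ in lexicographic order.
\item At $(p,s)$ with $s\geq1$, take the class of $t_s$. Its list is $(t_{s,c})$, with the clusters in decreasing order.
\end{itemize}
Denote the resulting quiver by $\hG$ and the character of its lattice by $\beta\mapsto\hxi^{\,\beta}$. We embed $L$ in this lattice by giving $\beta$ the multiplicities $m_{i,k}$ at $(p,0)$ and $D_{s,c}=\sum_{i\in c}d_i(\beta)$ at $(p,s)$. The dimension vector of the unfolded classes is then $\alpha$. The next two results are proved in Appendix \ref{A:roots}.

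\begin{lem}\label{Lem:form}
The quivers $\Gamma$ and $\hG$ induce the same bilinear form on $L$, and this form is positive definite on the vectors of rank zero. A vector $\beta\in\Z^{\hG_0}$ satisfies $\hxi^{\,\beta}=1$ if and only if $\beta\in L$ and $\xi^\beta=1$.
\end{lem}

\begin{prop}\label{Pr:roots}
A vector of $L$ is a positive root of $\Gamma$ if and only if it is a positive root of $\hG$.
\end{prop}

A related comparison, in the additive setting, is made in \cite{Hi2}. Together, the two statements give
\begin{equation}\label{Eq:R}
R_\xi=\{\beta\text{ a positive root of }\hG\mid\hxi^{\,\beta}=1\}\,,
\end{equation}
and they show that $\Sigma(R_\xi)$ is the same for both quivers.

\section{Connections from the additive quiver variety}\label{S:add}

The aim of this section is the following existence result. It makes no genericity assumption.

\begin{prop}\label{Pr:exist}
If $\alpha\in R_\xi$, there is a connection with exponents $(f_i)$ whose formal monodromies $h_i$ are of type $(\xi_{i,k},m_{i,k}(\alpha))_k$.
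\end{prop}

After tensoring with a connection of rank one, we may assume that $f_j=0$ and $\xi_{j,1}=1$ for $j\in I_p$, $p\in\Preg$. This does not change $\Gamma$, $\alpha$ or $R_\xi$. Define $q\in(\CC^\times)^{\Gamma_0}$ by $q_{[i,0]}=\xi_{i,1}$ and $q_{[i,k]}=\xi_{i,k+1}/\xi_{i,k}$ for $k\geq1$. Then $q^\beta=\xi^\beta$ for $\beta\in L$.

\subsection{From modules to connections}\label{ss:conn}
Let $y$ be a representation of the double of $\Gamma$ of dimension $\alpha$. Put $V^p=\bigoplus_{i\in I_p}V_i$ for $p\notin\Preg$, and $V=V^\infty$. For $p\in\Preg$ with $I_p=\{j\}$, put $V^p=V_{[j,1]}$, or $V^p=0$ if $l_j=1$. For $p\neq\infty$, the arrows of the third kind and their opposites form matrices
\[
C_p:V^p\to V\,,\qquad C_p^*:V\to V^p\,,
\]
which are square for $p\in\Pirr$. Let $\mu_p(y)$ be the contribution to the moment map of the arrows between vertices of $I_p$. The following lemma is essentially contained in \cite{HY1}, and we give a short proof in \S\ref{A:local}.

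\begin{lem}\label{Lem:local}
For $p\notin\Preg$, there is a $G$-equivariant polynomial map $y\mapsto A_p(y)\in z^{-2}\End(V^p)[z^{-1}]$ with the following property. For any $R\in\End(V^p)$, a connection $d-(A_p(y)+R/z+O(1))\,dz$ is formally equivalent to
\[
\bigoplus_{i\in I_p}\big(d-df_i-(\Lambda_i/z+O(1))\,dz\big)\,,\qquad\text{where }\ \bigoplus_i\Lambda_i=\delta(R)+\mu_p(y)\,.
\]
\end{lem}

We now add a framing. Consider the quadruples $(\lambda,y,v,w)$ with $\lambda\in\CC^{\Gamma_0}$, $v\in V$ and $w\in V^*$ such that
\begin{equation}\label{Eq:framed}
\mu(y)+\delta(vw)=\lambda\,,
\end{equation}
the graded components of $v$ generate the representation $y$, and $C_p$ is invertible for all $p\in\Pirr$. The condition on $v$ is the usual stability condition for framed quivers \cite{N}. Hence $G$ acts freely, the quotient $\mathcal X$ is a smooth variety, and the map $\lambda:\mathcal X\to\CC^{\Gamma_0}$ is a submersion. We write $\mathcal X_\lambda$ for its fibres, and we also write $V$ for the vector bundle on $\mathcal X$ induced by $V$. Taking traces in \eqref{Eq:framed} gives $wv=\lambda\cdot\alpha$.

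Fix a point $p_0\notin P$. To a quadruple we attach the following connection on the trivial bundle with fibre $V$:
\begin{equation}\label{Eq:nabla}
\nabla=d-A_\infty(y)\,dz_\infty-\sum_{p\in\Pirr}C_pA_p(y)C_p^{-1}\,dz_p+\sum_{p\in P\setminus\{\infty\}}C_pC_p^*\,\frac{d\zeta}{\zeta-p}+vw\,\frac{d\zeta}{\zeta-p_0}\,.
\end{equation}
It depends $G$-equivariantly on the quadruple.

We shall use the Poincar\'e-Dulac-Levelt normal form \cite[\S 16]{IY}. If $\Lambda$ is diagonalisable, then $d-(\Lambda/z+O(1))\,dz$ has a fundamental solution
\begin{equation}\label{Eq:Levelt}
(1+O(z))\,z^\Lambda z^K\,,
\end{equation}
where $K$ maps the $\nu$-eigenspace of $\Lambda$ into the sum of the eigenspaces for $\nu+1,\nu+2,\dots$. The monodromy is $\ee(\Lambda)\ee(K)$.

\begin{lem}\label{Lem:type}
Assume that $\ee(\lambda)=q$ and that $\operatorname{Re}\lambda_{[i,k]}>0$ for all $k\geq1$. Then, at the points of $P$, the connection \eqref{Eq:nabla} has exponents $(f_i)$, and $h_i$ is of type $(\xi_{i,k},m_{i,k}(\alpha))_k$.
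\end{lem}
\begin{proof}
Apply Lemma \ref{Lem:local} with $R=\sum_pC_pC_p^*+vw$ at $\infty$, and with $R=-C_p^*C_p$ in the frame $C_p$ at $p\in\Pirr$. By \eqref{Eq:framed} we get
\[
\Lambda_i=\nu_1-b_1b_1^*\,,
\]
where $\nu_1=\lambda_i$ and $b_k$ is the arrow $[i,k]\to[i,k-1]$. At $p\in\Preg$ the residue has the same form, with $\nu_1=0$ and $b_1=C_p$.

Put $\nu_{k+1}=\nu_k+\lambda_{[i,k]}$, so that $\ee(\nu_k)=\xi_{i,k}$ and $\operatorname{Re}\nu_k$ is strictly increasing. The relation at the vertex $[i,k]$ reads
\[
\nu_k-b_k^*b_k=\nu_{k+1}-b_{k+1}b_{k+1}^*\,,
\]
where $b_{l_i}=0$. By induction, $(\Lambda_i-\nu_k)b_1\cdots b_{k-1}=-b_1\cdots b_kb_k^*$, and hence $\prod_k(\Lambda_i-\nu_k)=0$. So $\Lambda_i$ is diagonalisable. Comparing the characteristic polynomials of $b_kb_k^*$ and $b_k^*b_k$ shows that $\nu_k$ has multiplicity $m_{i,k}(\alpha)$. By \eqref{Eq:Levelt}, the sums of the eigenspaces for $\nu_{k+1},\dots,\nu_{l_i}$ form the required flag.
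\end{proof}

\subsection{A compact family}
Assume that $\alpha$ is a positive root of $\Gamma$. Write $\alpha=g\alpha_0$ with $\alpha_0$ indivisible in $\Z^{\Gamma_0}$, and put $n_0=n/g$. Then $\alpha_0\in L$. By (K1), $\alpha_0$ is a root, and it is imaginary if $g\geq2$. Choose a real vector $\lambda_0$ such that
\begin{equation}\label{Eq:l0}
\lambda_0\cdot\alpha_0=0\,,\qquad\lambda_0\cdot\beta\neq0\ \text{ for }0<\beta<\alpha_0\,,\qquad(\lambda_0)_{[i,k]}>0\ \text{ for }k\geq1\,.
\end{equation}
This is possible because the first and last conditions define a non-empty open subset of $\alpha_0^\perp$, from which we remove finitely many proper hyperplanes.

\begin{lem}\label{Lem:inv}
There is a simple $\Pi^{\lambda_0}$-module $S$ of dimension $\alpha_0$ on which $C_p$ is invertible for all $p\in\Pirr$.
\end{lem}
\begin{proof}
By Theorem \ref{Thm:add}, $Z=\mu^{-1}(\lambda_0)$ is smooth and non-empty. It suffices to show that each $C=C_p$ is invertible on a dense subset of $Z$. If not, there is a point $y\in Z$ near which the rank of $C$ is constant and less than $n_0$. Choose a nonzero map $\theta:V\to V^p$ with $C\theta=0$ and $\theta C=0$. Since the rank is constant, $\tr(\theta\dot C)=0$ for every vector $\dot y\in T_yZ$.

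Now $T_yZ=\ker d\mu$ is the symplectic orthogonal of the tangent space to the orbit of $y$. So the vector which moves $C^*$ by $\theta$ and fixes all other arrows is tangent to the orbit. In other words, there is $\eta\in\operatorname{Lie}G$ with $[\eta,C^*]=\theta$ which commutes with all other arrows of the double. It is not a scalar, so it has an eigenspace $V'\subset\bigoplus_uV_u$ with $0<\dim V'<\alpha_0$.

We take the trace of the moment map on $V'$. The space $V'$ is stable under all arrows outside $C^*$, so each pair $a,a^*$ not belonging to $C,C^*$ contributes zero. Since $C\theta=\theta C=0$, the element $\eta$ also commutes with $CC^*$ and $C^*C$. The map $C$ intertwines these two operators, and it is bijective between the sums of their generalised eigenspaces for nonzero eigenvalues. As $C$ commutes with $\eta$, it remains bijective after intersecting with $V'$. Therefore $\tr(CC^*|_{V'})=\tr(C^*C|_{V'})$. We obtain $\lambda_0\cdot\dim V'=0$, which contradicts \eqref{Eq:l0}.
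\end{proof}

Let $O=\CC[\sigma_1,\sigma_2]/(\sigma_1,\sigma_2)^g$, and let $\mathcal P$ be the reduced Quot scheme of quotients $O^{n_0}\to\mathcal F$ of length $g$. This is the punctual Quot scheme of a smooth surface. It is projective and irreducible of dimension $gn_0-1=n-1$ by \cite{EL}. For $g=1$ it is $\PP^{n-1}$. Let $\mathcal V$ be the vector bundle of rank $g$ on $\mathcal P$ with fibres $\mathcal F$.

\begin{lem}\label{Lem:family}
There is a morphism $\varphi:\mathcal P\to\mathcal X_{\lambda_0}$ with $\varphi^*V\cong\mathcal V^{\oplus n_0}$.
\end{lem}
\begin{proof}
Let $\mathcal N$ be the smooth variety of Theorem \ref{Thm:add} for $(\alpha_0,\lambda_0)$. If $g\geq2$, its dimension $\Delta(\alpha_0)$ is at least $2$. So in all cases $O$ is a quotient of its local ring at $S$. Lifting along the principal bundle, we get a $\Pi^{\lambda_0}\otimes O$-module $\mathcal S$ which is free over $O$ and reduces to $S$.

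We claim that $\Pi^{\lambda_0}\to\End_O(\mathcal S)$ is surjective. Its image maps onto $\End(S)$ because $S$ is simple. Hence the image contains a lift of this matrix algebra, and it is the algebra of all matrices over some subalgebra $O'\subset O$. This subalgebra contains the traces of all cycles, which generate $\CC[\mathcal N]$ by \cite{LBP}. Thus $O'=O$.

For a point of $\mathcal P$, let $y$ be the module $\mathcal S\otimes_O\mathcal F$, which has dimension $\alpha$. It is an iterated extension of copies of $S$, so the $C_p$ are invertible for $p\in\Pirr$. A choice of basis of $\mathcal S$ identifies its space $V$ with $\mathcal F^{\oplus n_0}$. Take $w=0$ and $v=(e_1,\dots,e_{n_0})$, where the $e_k$ are the images of the basis vectors of $O^{n_0}$. By the claim, the submodules of $y$ are the $\mathcal S\otimes_O\mathcal F'$ for $O$-submodules $\mathcal F'\subset\mathcal F$. So $v$ generates $y$, and we have defined $\varphi$.
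\end{proof}

The last ingredient is computed in \S\ref{A:chern}.

\begin{lem}\label{Lem:chern}
We have $\int_{\mathcal P}c_{n-1}(\mathcal V^{\oplus n_0})>0$.
\end{lem}

\subsection{Removing the extra pole}

\begin{proof}[Proof of Proposition \ref{Pr:exist}]
For each positive integer $N$, choose $\lambda\in\CC^{\Gamma_0}$ with $\ee(\lambda)=q$ such that $\lambda-N\lambda_0$ stays bounded as $N\to\infty$. Since $q^\alpha=1$ and $\lambda_0\cdot\alpha=0$, the number $\kappa=-\lambda\cdot\alpha$ is a bounded integer. After changing one coordinate of $\lambda$ by a bounded integer, we may assume that $\kappa>0$. For large $N$, the hypotheses of Lemma \ref{Lem:type} hold by \eqref{Eq:l0}.

The map $\mathcal X\to\CC^{\Gamma_0}$ is a submersion, $\mathcal P$ is compact, and $\lambda/N\to\lambda_0$. So for large $N$, the flow of a lifted vector field deforms $\varphi$ to a continuous map $\mathcal P\to\mathcal X_{\lambda/N}$. Multiplying $w$ and all arrows $a^*$ by $N$ identifies $\mathcal X_{\lambda/N}$ with $\mathcal X_\lambda$. We obtain a continuous map
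\[
\psi:\mathcal P\to\mathcal X_\lambda\,,\qquad\psi^*V\cong\mathcal V^{\oplus n_0}\ \text{ as topological bundles}\,.
\]

Consider the connections \eqref{Eq:nabla} on $\mathcal X_\lambda$. At $p_0$ the residue is $-vw$, which acts by $\kappa$ on $v$ and by $0$ on $\ker w$. There is a unique horizontal section of the form $z^\kappa(v+O(z))$, and it depends continuously on the quadruple. Evaluate it at a fixed regular point close to $p_0$. This gives a nowhere vanishing section of $V$, which spans a trivial line subbundle $\ell\subset V$.

Let $M$ be the monodromy around $p_0$, based at the same point. By \eqref{Eq:Levelt}, $M-1$ vanishes on $\ell$ and has image in $\ell$. So it is a continuous section of $\Hom(V/\ell,\ell)$. This bundle has rank $n-1$ and Euler class $(-1)^{n-1}c_{n-1}(V)$. By Lemma \ref{Lem:chern}, the pullback of this class by $\psi$ is nonzero. Hence $M=1$ at some point of $\psi(\mathcal P)$.

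The corresponding connection has a regular singularity with trivial monodromy at $p_0$, so it extends to an algebraic connection on $\PP^1\setminus P$. It has the required formal data by Lemma \ref{Lem:type}.
\end{proof}

\section{Multiplicative quiver varieties for the unfolded quiver}\label{S:mult}

\subsection{The open subset of Stokes data}
Fix $p\in P$ and write $r=r_p$. Consider tuples $M_0,\dots,M_r\in\Gl(V)$ such that $M_0$ has eigenvalues among the $t_{0,i}\xi_{i,k}$, and each $M_s$ with $s\geq1$ is diagonalisable with eigenvalues among the $t_{s,c}$. Let $E_i$ be the sum of the generalised eigenspaces of $M_0$ for $t_{0,i}\xi_{i,1},\dots,t_{0,i}\xi_{i,l_i}$. By the choice of the $t_{s,c}$, we have $V=\bigoplus_iE_i$. Let $E_{s,c}$ be the $t_{s,c}$-eigenspace of $M_s$. We call the tuple \emph{transverse} if
\begin{equation}\label{Eq:transv}
V=E_{s,\leq c}\oplus E_{>c}\qquad\text{for all }s\geq1\text{ and all clusters }c\text{ of level }s\,.
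\end{equation}
Here $E_{>c}$ is the sum of the $E_i$ with $i$ greater than every element of $c$. For a simple module of dimension $\alpha$ over the multiplicative preprojective algebra of $\hG$, the two summands are the images of spaces on the legs $(p,s)$ and $(p,0)$. So \eqref{Eq:transv} says that certain square matrices formed from the arrows are invertible.

Now take a local Stokes datum in which each $h_i$ has eigenvalues among the $\xi_{i,k}$. For $1\leq s\leq r$ put
\[
T_s=t_{s+1}\cdots t_r\,,\qquad\hat u_s^\pm=T_su_s^\pm T_s^{-1}\in U_s^\pm\,,\qquad\gamma_s=(\hat u_s^-\hat u_{s+1}^-\cdots\hat u_r^-)^{-1}\in U_s^-\,,
\]
and let $\gamma_{r+1}=1$. Its \emph{unfolding} is the tuple
\begin{equation}\label{Eq:unfold}
M_0=h\,t_0\,\gamma_1^{-1}\,,\qquad M_s=\gamma_s\,t_s\hat u_s^+\,\gamma_s^{-1}\quad(1\leq s\leq r)\,.
\end{equation}

\begin{lem}\label{Lem:unfold}
Unfolding is an equivalence from these local Stokes data to transverse tuples. We have $M_0M_1\cdots M_r=\Phi_p$. Moreover, $M_0$ is conjugate to $ht_0$, and $M_s$ is conjugate to $t_s$ for $s\geq1$.
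\end{lem}
\begin{proof}
For $r=0$ there is nothing to prove. Otherwise, we have $\gamma_s^{-1}\gamma_{s+1}=\hat u_s^-$, $t_0t_1=T_1^{-1}$, $t_{s+1}=T_sT_{s+1}^{-1}$ and $T_r=1$. So the product telescopes:
\[
M_0\cdots M_r=h\,t_0\prod_{s=1}^rt_s\hat u_s^+\hat u_s^-=h\prod_{s=1}^rT_s^{-1}\hat u_s^+\hat u_s^-T_s=\Phi_p\,.
\]
The matrices $M_0$ and $t_s\hat u_s^+$ are block triangular, and their diagonal blocks have disjoint spectra. This gives the conjugacy classes, and it shows that $E_{\geq i}=V_{\geq i}$ and $E_{s,\leq c}=\gamma_sV_{\leq c}$. Since $\gamma_s$ preserves $V_{>c}$, the tuple is transverse. We also get $E_{1,\leq i}\cap E_{\geq i}=\gamma_1V_i$, and hence
\begin{equation}\label{Eq:grading}
V_i=M_0\,(E_{1,\leq i}\cap E_{\geq i})\,.
\end{equation}

Conversely, given a transverse tuple, define the $V_i$ by \eqref{Eq:grading}. They form a grading with $V_{\geq i}=E_{\geq i}$. By \eqref{Eq:transv}, there is a unique $\gamma_s\in U_s^-$ with $\gamma_sV_{\leq c}=E_{s,\leq c}$ for all $c$. On $\bigoplus_{i\in c}V_i$, it is the inverse of the projection from $E_{s,\leq c}\cap E_{\geq c}$ along $E_{>c}$. Then $\gamma_s^{-1}M_s\gamma_s$ lies in $t_sU_s^+$, which defines $\hat u_s^+$. Put $\hat u_s^-=\gamma_s^{-1}\gamma_{s+1}$. By \eqref{Eq:grading}, the map $M_0\gamma_1$ preserves the grading, so we can put $h=M_0\gamma_1t_0^{-1}$. This inverts \eqref{Eq:unfold}. Both constructions commute with morphisms.
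\end{proof}

Applying the lemma at each $p$, a Stokes representation unfolds to a solution of $\prod_{x\in X}M_x=1$. Its formal monodromies lie in the classes $\mathcal C_i$ exactly when the $M_x$ lie in the unfolded classes.

\begin{prop}\label{Pr:irr}
Unfolding is a bijection, on isomorphism classes, from the irreducible Stokes representations with $h_i\in\mathcal C_i$ to the irreducible solutions of $\prod_xM_x=1$ in the unfolded classes which are transverse at every $p$.
\end{prop}
\begin{proof}
It remains to compare subobjects. A Stokes subrepresentation is graded, so it is stable under the $t_s$ and hence under the $M_x$.

Conversely, let $V'$ be stable under all the $M_x$. The multiplicities of their restrictions define a vector $\beta\in\Z^{\hG_0}$. Taking the determinant of $\prod_xM_x=1$ on $V'$ gives $\hxi^{\,\beta}=1$. By Lemma \ref{Lem:form}, $\beta\in L$, which means that
\[
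\dim(V'\cap E_{s,c})=\sum_{i\in c}\dim(V'\cap E_i)\,.
\]
So $V'\cap E_{s,\leq c}$ and $V'\cap E_{>c}$ have complementary dimensions in $V'$. They intersect trivially by \eqref{Eq:transv}, and therefore $V'$ is transverse at every $p$. By Lemma \ref{Lem:unfold}, its inclusion into $V$ is a morphism of Stokes representations.
\end{proof}

\subsection{Solution of the problem}

\begin{thm}\label{Thm:Main}
For any unramified formal data $(f_i,\mathcal C_i)_{i\in I}$, the following are equivalent.
\begin{enumerate}
\item There is an irreducible algebraic connection on $\PP^1\setminus P$ with exponents $(f_i)$ and formal monodromies in the classes $\mathcal C_i$.
\item The equation $\prod_{x\in X}M_x=1$ has an irreducible solution in the unfolded classes.
\item The vector $\alpha$ belongs to $\Sigma(R_\xi)$.
\end{enumerate}
\end{thm}
\begin{proof}
Propositions \ref{Pr:RHB} and \ref{Pr:irr} show that (1) implies (2). Theorem \ref{Thm:CBH} and \eqref{Eq:R} show that (2) implies (3).

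Assume (3), and let $\Lambda$ be the multiplicative preprojective algebra of $\hG$ for the unfolded lists. Proposition \ref{Pr:exist} provides a connection whose formal monodromies are of type $(\xi_{i,k},m_{i,k}(\alpha))_k$. By Lemma \ref{Lem:unfold}, its Stokes representation unfolds to a transverse solution in which each $M_x$ has the type prescribed by $\alpha$. By Theorem \ref{Thm:CBS}(1), this solution comes from a point of $\Rep(\Lambda,\alpha)$.

On $\Rep(\Lambda,\alpha)$, each $M_x$ is annihilated by a fixed polynomial. So the projectors onto the spaces $E_i$ and $E_{s,c}$ are fixed polynomials in the $M_x$, and their ranks are locally constant. Hence the transverse points form an open subset, which we have just shown to be non-empty. By \eqref{Eq:R} and Theorem \ref{Thm:CBS}(3), this subset contains a simple module. By Theorem \ref{Thm:CBS}(2), we get an irreducible transverse solution in the unfolded classes. Propositions \ref{Pr:irr} and \ref{Pr:RHB} now give (1).
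\end{proof}

If $\Pirr$ is empty, then $L$ is the whole root lattice of $\Gamma$, and we obtain the following statement.

\begin{cor}\label{Cor:Boalch}
Assume that all poles other than $\infty$ are regular singular. An irreducible connection with the given formal data exists if and only if $\alpha$ is a positive root of $\Gamma$, $\xi^\alpha=1$, and $\Delta(\alpha)>\sum_k\Delta(\beta_k)$ for every decomposition of $\alpha$ into two or more positive roots $\beta_k$ with $\xi^{\beta_k}=1$.
\end{cor}

When all $r_{ij}\leq2$, the graph underlying $\Gamma$ is a simply-laced supernova graph, and Corollary \ref{Cor:Boalch} is the criterion conjectured by Boalch \cite{B3}.

\subsection{Final remarks}

\subsubsection{Cyclic quivers}
Take $P=\{\infty\}$ with three exponents such that $r_{ij}=2$ for $i\neq j$. Give each of them multiplicity $g$ and scalar formal monodromy $\xi_i$. The graph of $\Gamma$ is a triangle and $\alpha=(g,g,g)$. The imaginary roots are the nonzero multiples of $(1,1,1)$ and have $\Delta=2$, while the real roots have $\Delta=0$. So an irreducible connection exists if and only if $\xi_1\xi_2\xi_3$ is a primitive $g$-th root of unity.

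Similarly, take two poles with $r_p=1$, each having two exponents of multiplicity $g$ with scalar formal monodromy. The graph is a square, and the condition is that the product of the four scalars is a primitive $g$-th root of unity.

For $g\geq2$, these connections cannot be obtained from systems on the trivial bundle with scalar formal residues and no other poles. Indeed, the residue theorem would force the product of the scalars to be $1$. This is why the extra pole is needed in Section \ref{S:add}.

\subsubsection{Ramified formal types}
If the exponents involve fractional powers of $z$, neither the unfolding \eqref{Eq:unfold} nor Lemma \ref{Lem:local} applies. We do not solve the problem in that case. The argument with the extra pole is not specific to unramified types, but it requires a substitute for the variety $\mathcal X$.

\appendix

\section{Calculations for the root systems}\label{A:roots}

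\subsection{Proof of Lemma \ref{Lem:form}}
Let $\beta\in L$, and write $n=\rk\beta$ and $d_i=d_i(\beta)$ in this proof. A leg with multiplicities $m_k$ whose first vertex has dimension $d$ contributes $d^2+\sum_km_k^2$ to $(\beta,\beta)$, if we count that vertex. Summing over the legs of $\hG$ gives
\begin{equation}\label{Eq:form}
(\beta,\beta)=2n^2+\sum_{p\in P}\Big(\sum_{i\in I_p}\sum_km_{i,k}^2-n^2+\sum_{s=1}^{r_p}\Big(\sum_cD_{s,c}^2-n^2\Big)\Big)\,.
\end{equation}
Two indices $i,j\in I_p$ lie in different clusters of level $s$ exactly when $s\leq r_{ij}$. So the sum over $s$ equals $-\sum_{i,j\in I_p}r_{ij}d_id_j$.

In $\Gamma$, the vertices and arrows internal to a point $p\notin\Preg$ contribute
\[
\sum_i\Big(d_i^2+\sum_km_{i,k}^2\Big)-\sum_{i\neq j}(r_{ij}-1)d_id_j=n^2+\sum_{i,k}m_{i,k}^2-\sum_{i,j}r_{ij}d_id_j\,.
\]
For $p\in\Pirr$, the arrows to $I_\infty$ add $-2n^2$. A point of $\Preg$ contributes $\sum_km_{j,k}^2-n^2$ in total. The sum is again \eqref{Eq:form}. For $n=0$, this expression is a sum of squares which includes all the $m_{i,k}^2$, so it is positive definite.

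Finally, let $\beta\in\Z^{\hG_0}$ have multiplicities $m_{i,k}$ at $(p,0)$ and $m_{s,c}$ at $(p,s)$. By the definition of $t_0$,
\[
\hxi^{\,\beta}=\prod_{i,k}\xi_{i,k}^{m_{i,k}}\ \prod_{p,s,c}t_{s,c}^{\,m_{s,c}-\sum_{i\in c}\sum_km_{i,k}}\,.
\]
The last claim follows from the choice of the $t_{s,c}$. \qed

\subsection{Proof of Proposition \ref{Pr:roots}}
Let $Q$ be either $\Gamma$ or $\hG$. We describe the roots of $Q$ lying in $L$ in a way that does not depend on $Q$.

Let $\Theta\subset L$ be the set of vectors of rank one with non-negative multiplicities. Every vector of $L$ with non-negative multiplicities is a sum of elements of $\Theta$. Let $\Psi\subset L$ be the set of vectors with $m_{i,k'}=1$ and $m_{i,k}=-1$ for some $i$ and some $k\neq k'$, and all other multiplicities zero. Put
\[
F=\{\beta\in L\mid\rk\beta>0,\ \text{all }m_{i,k}\geq0,\ (\beta,\tau)\leq0\text{ for all }\tau\in\Theta\}\,.
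\]
An element of $\Theta$ has coordinates $0$ or $1$ in $\Z^{Q_0}$, and its support is a tree. An element of $\Psi$ with $k<k'$ is a sum of consecutive simple roots on a leg. So $\Theta$ and $\Psi$ consist of real roots of $Q$. Their reflections generate a group $W_L$ which acts on $L$, independently of $Q$, and preserves the roots of $Q$.

We claim that the roots of $Q$ in $L$ are exactly the elements of $\pm W_L(\Theta\cup\Psi\cup F)$. We shall also see that the roots of rank zero lie in $\Psi$. The proposition follows, since a root of nonzero rank has the sign of its rank, and an element of $\Psi$ is positive exactly when $k<k'$.

\medskip

\emph{Every root in $L$ has this form.} A root of rank zero has $(\beta,\beta)=2$ by Lemma \ref{Lem:form}. By \eqref{Eq:form}, it has two nonzero multiplicities, equal to $1$ and $-1$, and all $D_{s,c}$ vanish. So it lies in $\Psi$.

Let $\beta$ be a root of rank $n>0$. The reflections at the vertices of a leg permute the multiplicities on that leg and preserve the rank, so they send $\beta$ to positive roots. The last multiplicity on a leg is a coordinate of the root, or is its rank. Hence all $m_{i,k}\geq0$.

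If $\beta\notin\Theta\cup F$, then $n\geq2$ and $(\beta,\tau)>0$ for some $\tau\in\Theta$. The vector $\beta-n\tau$ has rank zero, so
\[
0\leq(\beta-n\tau,\beta-n\tau)\leq2-2n(\beta,\tau)+2n^2\,.
\]
Thus $(\beta,\tau)\leq n$. The root $\beta-(\beta,\tau)\tau$ therefore has rank in $\{0,\dots,n-1\}$, and we conclude by induction.

\medskip

\emph{Every $\beta\in F$ is a root.} A general representation of $Q$ of dimension $\beta$ has the following properties. Its leg arrows are injective. If $Q=\Gamma$, the map $C_p$ is injective for $p\in\Preg$ and invertible for $p\in\Pirr$. If $Q=\hG$, then for each $p$, $s\geq1$ and $c$, the central space is the direct sum of the images of two leg spaces: the one on $(p,s)$ corresponding to the clusters $\leq c$, and the one on $(p,0)$ corresponding to the indices $>c$.

These properties pass to direct summands. So the roots $\beta_1,\dots,\beta_l$ given by (K2) lie in $L$ and have non-negative multiplicities. In particular, their ranks $n_k$ are positive. Each $\beta_k$ is a sum of elements of $\Theta$, so $(\beta,\beta_k)\leq0$. Since $(\beta_{k'},\beta_k)\geq0$ for $k'\neq k$, it follows that $(\beta_k,\beta_k)\leq0$.

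For $k\neq k'$, the vector $\gamma=n_{k'}\beta_k-n_k\beta_{k'}$ has rank zero, and these inequalities give $(\gamma,\gamma)\leq0$. Hence $\gamma=0$ by Lemma \ref{Lem:form}. So $\beta$ is a rational multiple of the imaginary root $\beta_1$, and it is a root by (K1). \qed

\section{Calculations for the connections}\label{A:conn}

\subsection{Proof of Lemma \ref{Lem:local}}\label{A:local}
Let $D$ be the block scalar matrix acting on $V_i$ by $f_i'=df_i/dz$. For $i<j$ in $I_p$, denote the arrows $i\to j$ by $a_{ji,s}$, with $1\leq s<r_{ij}$. Let $u$ be the block lower unipotent matrix with entries
\[
u_{ji}=\sum_sa_{ji,s}z^s\,.
\]
Let $\mathfrak n$ be the space of strictly block upper triangular matrices whose $(i,j)$ block is a combination of the powers $z^{-s-1}$ with $1\leq s<r_{ij}$. Let $\pi$ be the projection onto $\mathfrak n$ which discards all other blocks and powers. As $u=1+O(z)$, the map $\eta\mapsto\pi(\eta u^{-1})$ is a unipotent endomorphism of $\mathfrak n$. So there is a unique $\eta\in\mathfrak n$, depending polynomially and equivariantly on $y$, with
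\[
\pi(\eta u^{-1})_{ij}=-\sum_sa_{ji,s}^*z^{-s-1}\,.
\]
Define $A_p(y)$ and $R_0$ by
\[
u(D+\eta)u^{-1}=A_p(y)+R_0/z+O(1)\,.
\]
The matrix $uDu^{-1}$ is block lower triangular with diagonal $D$, and $D$ has no residue. Also, $u\eta u^{-1}=\eta+[u-1,\eta u^{-1}]$. Therefore
\[
\delta(R_0)=\Res\delta\big([u-1,\eta u^{-1}]\big)=-\sum_{i<j}\sum_s[a_{ji,s},a_{ji,s}^*]=-\mu_p(y)\,.
\]

A gauge transformation by $u$ turns $A_p(y)+R/z+O(1)$ into $D+\eta+(R-R_0)/z+O(1)$. Next, we solve $(D+\eta)\phi=\phi D$ for a block upper unipotent series $\phi$. The equation is
\[
(f_j'-f_i')\,\phi_{ij}=\eta_{ij}+\sum_{i<k<j}\eta_{ik}\phi_{kj}\,.
\]
Since clusters are intervals, $r_{ik}\leq r_{ij}$ for $i<k<j$. By induction on $j-i$, the right-hand side has a pole of order at most $r_{ij}$, whereas $f_j'-f_i'$ has a pole of order $r_{ij}+1$. Thus $\phi=1+O(z)$. After a gauge transformation by $\phi$, the connection matrix is $D+B$ with $B=(R-R_0)/z+O(1)$.

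Finally, we look for an off-diagonal series $Y=O(z)$ such that the gauge transformation $1+Y$ produces a block diagonal matrix $D+\tilde B$. This amounts to
\[
\tilde B=\delta(B+BY)\,,\qquad[D,Y]=\tilde B-B-BY+Y\tilde B+dY/dz\,.
\]
On off-diagonal blocks, the inverse of $[D,-]$ raises the order in $z$ by at least two. The right-hand side lowers the order in $Y$ by at most one. So the equations can be solved by iteration. The residue of $\tilde B$ is $\delta(R-R_0)=\delta(R)+\mu_p(y)$. \qed

\subsection{Proof of Lemma \ref{Lem:chern}}\label{A:chern}
For $g=1$ we have $\mathcal V=\mathcal O_{\PP^{n-1}}(1)$, and the integral equals $n$. Assume that $g\geq2$. Since $\mathcal V$ has rank $g$ and $n=gn_0$,
\[
c_{n-1}(\mathcal V^{\oplus n_0})=n_0\,c_g(\mathcal V)^{n_0-1}c_{g-1}(\mathcal V)\,.
\]
We use the following fact twice \cite[Proposition 14.1]{Fu}. If a section of a vector bundle on a variety vanishes in the expected codimension, then the top Chern class is represented by a cycle supported on the zero locus, with positive multiplicity on each component.

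The vectors $e_2,\dots,e_{n_0}$ are sections of $\mathcal V$. Their common zero locus is the punctual Hilbert scheme $\mathcal H$ of quotients $O/J$ of length $g$. It is irreducible of dimension $g-1$, by \cite{EL} in rank one, and this is the expected dimension. So $c_g(\mathcal V)^{n_0-1}\cap[\mathcal P]$ is a positive multiple of $[\mathcal H]$.

On $\mathcal H$, the section $e_1$ vanishes nowhere, so $c_{g-1}(\mathcal V)$ is the top Chern class of $\mathcal V/\mathcal Oe_1$. The section $\sigma_1e_1$ of this quotient vanishes exactly when $\sigma_1$ is a scalar in $O/J$. As $\sigma_1$ is nilpotent, this means that $\sigma_1\in J$, that is, $J=(\sigma_1,\sigma_2^g)$. The zero locus is a single point, so $\int_{\mathcal H}c_{g-1}(\mathcal V)>0$. \qed

\end{document}
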